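\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{empt}[prop]{}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{nota*}{Notation}
\numberwithin{equation}{prop}

\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}_t}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Hom}{\mathrm{Hom}}
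\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Hard Lefschetz Theorem for semisimple coefficients\\ in $p$-adic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the relative Hard Lefschetz Theorem and the decomposition theorem for all semisimple overholonomic arithmetic $\D$-modules with Frobenius structure, over any perfect field.
\end{abstract}

\tableofcontents

\section*{Introduction}

Caro proved the relative Hard Lefschetz Theorem for $\iota$-pure arithmetic $\D$-modules \cite[2.7]{Ca}. Purity requires a finite base field. We remove both restrictions (see \ref{decomposition} and \ref{HL}).

\begin{thm*}
Let $k$ be any perfect field of characteristic $p>0$. Let $f\colon X\to Y$ be a proper morphism of realizable $k$-varieties and let $\E\in\Hol(X/K)$ be semisimple.
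\begin{enumerate}
\item The complex $f_+\E$ is a direct sum of shifts of simple objects of $\Hol(Y/K)$.
\item If $f$ is projective and $\eta$ is a Chern class of a relative hyperplane, then
$\eta^r\colon \HH^{-r}f_+\E\to\HH^{r}f_+\E(r)$ is an isomorphism for every $r\geq0$.
\end{enumerate}
\end{thm*}

This is the $p$-adic analogue of Kashiwara's conjecture \cite{Ka}. Semisimplicity cannot be dropped (see \ref{final}). Over a finite field the theorem follows from \cite{Ca,AC}, because simple objects are pure by \cite{Ab,AE}. Over an infinite field an $F$-isocrystal need not descend to a finitely generated field, so it cannot be spread out.

Over $\mathbb C$, Kashiwara's conjecture is a theorem of Mochizuki \cite{Mo}, after work of Sabbah. For perverse sheaves there is also Drinfeld's arithmetic proof \cite{Dr}, completed by B\"ockle--Khare and Gaitsgory. For $\ell$-adic sheaves in characteristic $p$, Hard Lefschetz is known for arithmetic sheaves and for their rank one twists \cite{EK,Zu}. To our knowledge the general $\ell$-adic case is open, and we do not treat it.

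Like Drinfeld, we deform a hypothetical counterexample to one which is periodic under Frobenius. The main new ingredient is a closing lemma (\ref{closing}), which replaces his use of de Jong's conjecture. We perturb the dynamics so as to close up an almost periodic orbit, as in complex dynamics \cite{FS}, and then follow this orbit while the perturbation returns to zero. The dynamical system is the Frobenius pull-back on a moduli space of connections, proposed by Deligne. Over a fixed finite field, Abe and Yu \cite{AY} construct it and prove that its periodic points are nondegenerate. We need these facts in families, so we include proofs. We also need to show that the system is polarized.

Chapter 1 sets up this dynamical system and Chapter 2 proves the closing lemma. In Chapter 3 we deduce a specialization theorem for $F$-isocrystals on varieties which need not lift to characteristic zero. Chapter 4 reduces the main theorem to it by means of Fourier transforms. A reduction of perverse sheaves to local systems in the same spirit, by a different transform, is due to Wen \cite{We}. The last step is Caro's argument with the Radon transform.

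\bigskip

Throughout, $\V$ is a complete discrete valuation ring of mixed characteristic $(0,p)$, with perfect residue field $k$ and fraction field $K$. It is endowed with an automorphism $\sigma$ lifting the $q$-th power map, where $q=p^s$. We may replace $\sigma$ by a power.

\begin{nota*}
We use the six operations and the t-structure of \cite[\S1]{AC}. As in \cite{Ca}, $\Hol(X/K)$ is the thick category generated by the overholonomic modules admitting a Frobenius structure for some power of $\sigma$. Its objects have finite length, and its simple objects admit such a structure. Chapter 1 of \cite{Ca} does not involve weights and holds over $k$. We identify the smooth objects with overconvergent isocrystals, and their cohomology with rigid cohomology. Analytic spaces are those of Berkovich.

Let $X$ be smooth and proper and let $D$ be a strict normal crossing divisor. A \emph{log isocrystal} on $(X,D)$ is a coherent log crystal up to isogeny whose realizations on the generic fibers of local liftings are locally free with nilpotent residues. It is not assumed to be convergent, but it is so if it has a Frobenius structure. We use the following results.
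\begin{enumerate}
\item[(A)] Convergent log isocrystals are equivalent to overconvergent isocrystals on $X\setminus D$ with unipotent monodromy along $D$ \cite[6.4.5]{KeI}. Their log crystalline cohomology is rigid cohomology \cite{Sh}. Every overconvergent $F$-isocrystal becomes of this type after an alteration \cite[2.4.4]{KeIV}.
\item[(B)] Over a finite field, an absolutely simple overconvergent $F$-isocrystal on a smooth variety is $\iota$-pure (\cite[4.2.2]{Ab}, \cite[2.7]{AE}). The functor $f_!$ preserves upper bounds on weights, $f_+$ preserves lower bounds, and pure modules are semisimple in $\Hol$ \cite[Main Theorem, 4.3.1]{AC}.
\end{enumerate}
\end{nota*}

\section{Frobenius on the moduli of connections over a curve}

\begin{empt}
\label{setup}
Let $B$ be an integral smooth affine $\F_p$-scheme, which we shrink freely. Let $\fB$ be a smooth formal lifting over $\Z_p$, $\phi$ a lifting of its absolute Frobenius, and $S$ its generic fiber. A point $b\in B(k')$, with $k'$ perfect, has a Teichm\"uller lifting $[b]\in\fB(W(k'))$.

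Let $\fC$ be a smooth projective curve over $\OO(\fB)$, with geometrically connected fibers of genus $\geq2$ and canonical bundle $\omega$. Let $\Delta$ be a union of disjoint sections, $e$ a section disjoint from $\Delta$, $z$ a parameter along $e$, and $\partial=d/dz$.

Fix $r\geq1$. A \emph{connection} is a bundle of rank $r$ and degree $0$ on a base change of $\fC$, with a logarithmic connection along $\Delta$ whose residues have characteristic polynomial $t^r$. Over a field of characteristic zero its saturated horizontal subsheaves have degree $0$. It is then semistable, and S-equivalence means having the same semisimplification.

Semistable connections have a quasi-projective moduli scheme $M$ over $\OO(\fB)$ (\cite{Si}, \cite[1.1]{La}). It is the quotient $R/\!/G$ of a scheme of framed connections by a special linear group. Put
$$u=\OO\oplus\omega,\qquad \Theta(E)=\det R\Gamma(E\otimes u)^{-1}.$$
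The Koszul complex of two sections generating $\omega$ shows that $\det R\Gamma(E\otimes\omega^j)$ is an affine function of $j$. Hence, if we polarize $\fC$ by $\omega$, the linearization defining $M$ is a positive rational multiple of $\Theta$. A power of $\Theta$ therefore descends to a very ample bundle $\OO(1)$ on $M$.

We write $\widehat R\subset R^\an$ and $\widehat M\subset M^\an$ for the generic fibers of the $p$-adic completions. The map $\widehat R\to\widehat M$ is a surjection of compact spaces \cite{Se}, hence a topological quotient.
\end{empt}

\begin{empt}
\label{domain}
On $R/p$, the coefficients of the characteristic polynomial of the $p$-curvature are sections of the bundles $\omega(\Delta)^{pi}$. Their coordinates $h_j$ are invariant functions. For some $a\geq1$ the $h_j^{p^a}$ descend to functions $g_j$ on $M/p$. Their zero locus is the locus of nilpotent $p$-curvature. It is proper over $B$, because the $p$-Hitchin morphism is proper (\cite[5.3]{La}, \cite[5.2]{La2}). On $\widehat M$ put
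$$\nu=\max(|p|,|g_j|),\qquad U^+=\{\nu<1\},\qquad U=\{\nu\leq|p|^{1/p}\}.$$
The domain $U$ is compact. The domain $U^+$ is the tube of a subscheme proper over $B$, so it is open in $M^\an$.
\end{empt}

\begin{lemm}
\label{theoremA}
For every coherent sheaf $\mathcal F$ on $U$, the sheaf $\mathcal F(m)$ is globally generated for $m\gg0$.
\end{lemm}

\begin{proof}
A formal model of $U$ is obtained by adjoining the $\wt g_j^{\,p}/p$, where the $\wt g_j$ are local liftings. Modulo $p$ these functions do not depend on the liftings. The special fiber is thus closed in the product of $\{g_j^p=0\}$ with an affine space. So it is projective over an affine scheme, with $\OO(1)$ ample. Choose a $p$-torsion free model of $\mathcal F$. For $m\gg0$ its reduction twisted by $\OO(m)$ is globally generated and has no $H^1$. The generating sections therefore lift.
\end{proof}

\begin{lemm}
\label{lattice}
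Let $E$ be a connection over a complete discretely valued field. Suppose that its fiber at the Gauss point of $\fC$ has a lattice $\Lambda$ stable under $\nabla_\partial$. Let $a_i$ be the nonleading coefficients of the characteristic polynomial of $\nabla_\partial^p$ on $\Lambda/p$. Then $[E]\in\widehat M$ and $\nu(E)=\max(|p|,|a_i|^{p^a})$.
\end{lemm}

\begin{proof}
The sections of $E$ which lie in $\Lambda$ form an integral model. Langton's theorem \cite[5.3]{La} gives a semistable model, for which the formula holds by definition. It remains to see that the $a_i$ modulo $p^{1/2}$ do not depend on $\Lambda$.

Adjoin $p^{1/2}$. Using the lattices $\Lambda'+p^{j/2}\Lambda$, we need only compare lattices with $p^{1/2}\Lambda\subset\Lambda'\subset\Lambda$. Let $g$ be the matrix of the inclusion, and let $\Psi,\Psi'$ be liftings of the matrices of $\nabla_\partial^p$. Then $\Psi g\equiv g\Psi'$ modulo $p$. Hence $g^{-1}\Psi g\equiv\Psi'$ modulo $p^{1/2}$.
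\end{proof}

\begin{lemm}
\label{GIT}
Let $A$ be the algebra of an affinoid domain of $M^\an$. Every $G$-invariant analytic function on its preimage in $R^\an$ belongs to $A$.
\end{lemm}

\begin{proof}
The preimage is the analytification of a closed $G$-stable subscheme of $\mathbb V_A$, where $\mathbb V$ is a representation of $G=\mathrm{SL}_N$ over $\Z_p$. Its ring of algebraic invariants is $A$. Extend the given function $f$ to an entire series $\sum f_n$ on $\mathbb V_A$, with $f_n$ homogeneous of degree $n$.

Let $\square=\det(\partial/\partial g_{ij})$ be Cayley's operator. The invariant integral on $G$ sends a monomial $w$ of degree $Nm$ in the matrix entries to $\square^m w/\square^m(\det^m)$, and kills the other monomials. The denominator is $\prod_{j=1}^m j(j+1)\cdots(j+N-1)$, whose valuation is $O(m)$. The integral therefore extends continuously to $\OO(G^\an)$. So the Reynolds operator $\natural$ extends to analytic functions, and $\sum f_n^\natural$ is an entire series which still restricts to $f$.

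The ring $\Z_p[\mathbb V]^G$ has finitely many homogeneous generators \cite{Se}. Write $f_n^\natural$ as a polynomial of degree $\leq n$ in them, with coefficients of norm at most $\|f_n^\natural\|$. The generators restrict to elements of $A$, so the restricted series converges in $A$.
\end{proof}

\begin{empt}
\label{V}
For a connection over a complete valued field, let $\varrho(E)=|p|^{1/(p-1)}/\|\nabla_\partial\|_{\mathrm{sp}}$ be its radius of convergence at the Gauss point. It is the minimum of the radii of the constituents of $E$. It is lower semicontinuous in families, since each $\|\nabla_\partial^n\|$ is continuous. Thus $\varrho$ is a lower semicontinuous function on $U^+$. Nilpotence of the $p$-curvature gives $\varrho>|p|^{1/(p-1)}\geq|p|$ there.

Let $R^+\subset R^\an$ be the preimage of $U^+$. Two local logarithmic liftings of the relative Frobenius $F$ are congruent modulo $p$. Since $\varrho>|p|$, Taylor series glue the pull-backs of the universal connection over $\phi^*R^+$. This gives an invariant morphism $\phi^*R^+\to M^\an$, $E\mapsto[F^*E]$.

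The pull-back of a lattice has zero $p$-curvature modulo $p$. By \ref{lattice} and the density of rigid points, our morphism takes values in $\{\nu=|p|\}$. As $F^*$ is exact, it factors through a map on $\phi^*U^+$. This map is continuous by \ref{setup}, and then analytic by \ref{GIT}. We obtain an $S$-morphism
$$V_p\colon\phi^*U^+\to U^+.$$
It satisfies $\varrho(F^*E)\geq\varrho(E)^{1/p}$ \cite[10.3.2]{KeB}.
\end{empt}

\begin{prop}
\label{polarization}
There exists $\mu<1$ such that $V_p^*\OO(1)\cong\OO(p)$ over $\phi^*\{\varrho>\mu\}$.
\end{prop}

\begin{proof}
By \ref{GIT}, it suffices to construct an isomorphism $\Theta(F^*E)\cong\Theta(E)^p$, functorial in families $E$ over affinoid algebras $A$ with $\varrho>\mu$.

a) Let $W$ be the complement of the disc $|z|<\mu$ around $e$. Let $\mathrm{res}$ denote restriction to the circle $|z|=\mu$. The Taylor series gives a horizontal trivialization $\epsilon\colon E\cong E_e\otimes\OO$ on a disc of radius $>\mu$. We claim that there is a continuous $A$-linear map
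$$\tau_E\colon\Gamma(W_A,E\otimes u)\to E_e\otimes\Gamma(W_A,u),$$
unique modulo compact operators, such that $\mathrm{res}\circ\tau_E-\epsilon\circ\mathrm{res}$ is compact.

Using $\epsilon$ and $dz$, split sections on the circle into polar and regular parts. The regular part of $\epsilon\circ\mathrm{res}$ is compact, since it converges on a larger disc. By Mayer--Vietoris, its polar part $\mathrm{pol}_E$ is a two-term complex computing $R\Gamma(E\otimes u)$. So $\mathrm{pol}_E$ is a Fredholm operator. The same holds for the constant connection $E_e\otimes\OO$. Our condition thus reads $\mathrm{pol}_{E_e\otimes\OO}\circ\tau_E\equiv\mathrm{pol}_E$ modulo compact operators, which proves the claim.

The operator $\tau_E$ is Fredholm of index $0$. Since $\chi(u)=0$, its determinant line is $\Theta(E)^{-1}$, once $\det R\Gamma(u)$ is trivialized over $\fB$. This line depends only on $\tau_E$ modulo compact operators. Indeed, it is locally trivialized by any invertible operator in this class, and two such trivializations differ by a Fredholm determinant \cite{Sr}.

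b) Let a superscript $(p)$ denote base change by $\phi$. Modulo $p$, duality gives $F_*\omega=(F_*\OO)^\vee\otimes\omega^{(p)}$. Hence $F_*u$ and $(u^{(p)})^{\oplus p}$ have the same rank and determinant. They are therefore isomorphic on the complement of $e$ over the generic point of $B$, and so over $B$ after shrinking.

By Elkik's theorem, $F$ and this isomorphism have overconvergent liftings on $\fC\setminus e$, the lifting $\Phi$ of $F$ being logarithmic along $\Delta$. Take $\mu$ close to $1$. Then $\Phi$ is finite flat of degree $p$ from $W$ onto the complement of the open disc of radius $\mu^p$. It matches the boundary circles, and $\Phi_*u\cong(u^{(p)})^{\oplus p}$ there. Moreover $F^*E|_W=\Phi^*E$, compatibly with the horizontal trivializations.

Form $\tau_E$ with the radius $\mu^p$. By the projection formula and the uniqueness in a), $\tau_{F^*E}\equiv\tau_E^{\oplus p}$ modulo compact operators. Now take determinant lines.
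\end{proof}

\begin{empt}
\label{summary}
Take $q=p^s$ so large that $|p|^{1/(q(p-1))}>\mu$. Denote base change by $\phi^s$ with a prime, and let $V\colon U'\to U$ be the $s$-th iterate of $V_p$. The set
$$\Omega=\{\nu<|p|^{1/p},\ \varrho>\mu\}\subset U$$
is open in $M^\an$ and contains the compact set $V(U')$. Over $\Omega'$ we have $V^*\OO(1)\cong\OO(q)$. For $b\in B(\F_{q^n})$, the iterate $V^n$ is an endomorphism of the fiber $U_{[b]}$.
\end{empt}

\begin{prop}[compare {\cite[\S7.3]{AY}}]
\label{transversal}
At a rigid fixed point $y$ of $V^n$ in $U_{[b]}$, the tangent map of $V^n$ does not have the eigenvalue $1$.
\end{prop}

\begin{proof}
After extending scalars, represent $y$ by a direct sum $E$ of absolutely simple connections. Frobenius permutes the summands. After replacing $n$ by a multiple, each summand has a Frobenius structure. By (B) we may choose it of weight $0$. We show that all eigenvalues then have positive weight.

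Let $(\mathcal R,\m)$ be the ring of deformations of $E$ framed at $e$. Let $J$ be the ideal of the locus where the unframed deformation is trivial. Frobenius acts on $\mathcal R$. Its eigenvalues on $J/\m J$ occur in $H^1_{\mathrm{rig}}(\End E)$, so they have weight $\geq1$. The other eigenvalues on $\m/\m^2$ occur in $\End(E_e)$, and have weight $0$. Hence all weights on $J/(J\cap\m^N)$ are positive.

By Luna's slice theorem, the completed local ring of $U_{[b]}$ at $y$ embeds equivariantly in $\mathcal R$, and its maximal ideal $\m_y$ maps into $J$. Chevalley's lemma gives $\m_y\cap\m^N\subset\m_y^2$ for large $N$. So $\m_y/\m_y^2$ is a subquotient of $J/(J\cap\m^N)$.
\end{proof}

\begin{rem}
\label{product}
Given finitely many curves over $\fB$, we take the products over $S$ of the spaces above and the tensor product of the bundles $\OO(1)$. Then \ref{theoremA}, \ref{summary} and \ref{transversal} still hold. These are the only properties used in the next chapter.
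\end{rem}

\section{A closing lemma}

\begin{empt}
Suppose that $k$ is algebraically closed. By Lang's theorem $\sigma$ fixes a uniformizer. So $K_1=K^\sigma$ is finite over $\Q_p$, and $K=K_1\otimes_{W(\F_q)}W(k)$. Put $K_n=K^{\sigma^n}$. We keep the notation of \ref{summary}, and we fix $\xi\in B(k)$ lying over the generic point of $B$. If $x\in U_{[\xi]}(K)$, then $\sigma x\in U'_{[\xi]}(K)$.
\end{empt}

\begin{theo}
\label{closing}
Let $x\in U_{[\xi]}(K)$ satisfy $V(\sigma x)=x$. Let $Z$ be the Zariski closure of $x$ in the $\Q_p$-analytic space $U$, and let $Z_0\subsetneq Z$ be a closed analytic subset. Then there exist $n\geq1$, a point $b\in B(\F_{q^n})$, and a rigid point of $(Z\setminus Z_0)_{[b]}$ fixed by $V^n$.
\end{theo}

\begin{proof}
0. The space $Z$ is reduced and irreducible, and $x$ lies over the Shilov point of $S$. So the general fibers of $Z\to S$ have dimension $\dim Z-\dim S$. By generic smoothness, $Z\to S$ is smooth at $x$.

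Let $Y\subset Z'$ be the Zariski closure of $\sigma x$. The finite map $Z'\to Z$ sends $Y$ onto $Z$. Hence $Y$ is an irreducible component of $Z'$, and by smoothness it is a neighborhood of $\sigma x$. Moreover $V(Y)\subset Z$.

\medskip
1. \emph{Passage to cones.} Embed $M$ in $\PP^{N-1}$ by $\OO(1)$. A tilde denotes the cone in $\A^N_S\setminus\{0\}$, and $\|\cdot\|$ is the maximum norm. By \ref{summary}, $V$ lifts to a map $V\colon\wt\Omega'\to\wt U$ which is homogeneous of degree $q$. Replace $\Omega$ by a relatively compact open neighborhood of $V(U')$. Then there is $C>1$ with
\begin{equation}
\label{growth}
C^{-1}\|z\|^q\leq\|Vz\|\leq C\|z\|^q\qquad(z\in\wt\Omega').
\end{equation}
We may choose a lifting $\wt x$ of $x$ with $V(\sigma\wt x)=\wt x$. This amounts to solving $\lambda=v\,\sigma(\lambda)^q$ for a given $v\in K^\times$. After a totally ramified extension of $K_1$ we can match the valuations. We then solve in $k$ and lift by contraction. By \eqref{growth}, $C^{-1}\leq\|\wt x\|\leq C$.

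Fix $\varepsilon<C^{-2}$. Consider the points of $\wt U$ at fiberwise distance $\leq\varepsilon$ from a point $w$ of the cone over $V(U')$ with $C^{-1}\leq\|w\|\leq C$. They form a compact set $\mathcal A$. For $\varepsilon$ small enough, $\mathcal A\subset\wt\Omega$.

\medskip
2. \emph{A uniform inequality.} Let $d$ be the relative dimension of $\wt Z/S$ at $\wt x$. Choose $d$ of the coordinates so that the resulting projection $\pi\colon\wt Z\to\A^d_S$ is \'etale at $\wt x$. Let $\mathcal K$ be the compact part of $\wt Z$ where $C^{-2q-1}\leq\|z\|\leq C^{2q+1}$.

By \ref{theoremA}, there is a function $c$ on $\wt Z$ with $c(\wt x)\neq0$ which vanishes on $\wt Z_0$ and on the ramification locus of $\pi$. Replacing $c$ by a power, we may assume that it kills $\Omega^1_{\wt Z/\A^d_S}$ on $\mathcal K$.

Let $\mathcal I$ be the ideal of the diagonal of $\mathcal K\times_S\mathcal K$. It is generated by the coordinates of $w-z$. The coordinates of $c(z)(w-z)$ lie in $(\pi(w-z))+\mathcal I^2$. By compactness, after multiplying $c$ by a small constant, we have $|c|\leq\varepsilon$ on $\mathcal K$ and
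\begin{equation}
\label{star}
|c(z)|\,\|w-z\|\leq\max\bigl(\|\pi(w-z)\|,\|w-z\|^2\bigr)\qquad\text{on }\mathcal K\times_S\mathcal K.
\end{equation}

\medskip
3. \emph{An almost periodic orbit.} We claim that the point $([\xi],\wt x,\sigma\wt x)$ of $\A^{2N}_S$ is a limit of points $([b],z,\sigma z)$ with $b\in B(\F_{q^n})$ and $z\in K_n^N$, for varying $n$.

Truncating Teichm\"uller expansions, we approximate $\wt x$ by a point $z$ with coordinates in $K_1\otimes W(A)$. Here $A\subset k$ is the perfection of a finitely generated ring containing $\OO(B)$ and $\F_q$. Given finitely many polynomials $g$ over $\OO(S)$, invert in $A$ the leading Teichm\"uller coefficients of the nonzero values $g([\xi],z,\sigma z)$. Specializing at a closed point of $A$ then preserves all their absolute values. This proves the claim.

Since $\wt Z/S$ is smooth at $\wt x$, Newton's lemma moves these points $z$ into $\wt Z_{[b]}(K_n)$, by amounts tending to zero. By continuity we find $b$ and $z^\circ\in\wt Z_{[b]}(K_n)$ such that $\sigma z^\circ$ is a smooth point of dimension $d$ of $(\wt Y\cap\wt\Omega')_{[b]}$, and
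\begin{equation}
\label{start}
C^{-2}<\|z^\circ\|<C^2,\qquad \|V(\sigma z^\circ)-z^\circ\|<|c(z^\circ)|^2.
\end{equation}

\medskip
4. \emph{Closing the orbit.} For $i\in\Z/n$ put $b_i=\sigma^i[b]$. Let $T$ be the $K_n$-analytic space of tuples $(z_i)_{i\in\Z/n}$ with
$$z_{i+1}\in(\wt Y\cap\wt\Omega')_{b_i}\subset\wt Z_{b_{i+1}},\qquad C^{-2}<\|z_i\|<C^2.$$
It has no boundary. Put $w_i=V(z_{i+1})\in\wt Z_{b_i}$ and $\delta_i=\|w_i-z_i\|$.

The part of $T$ where all $\delta_i\leq\varepsilon$ is compact. Indeed, there $\|w_i\|=\|z_i\|$. Applying \eqref{growth} to the largest and the smallest $\|z_i\|$ gives $C^{-1}\leq\|z_i\|\leq C$. So every $z_i$ lies in $\mathcal A$.

Let $\mathbb D$ be the open unit disc, with coordinate $t$. By \eqref{start}, there are vectors $v_i\in K_n^d$ of norm $\leq1$ such that the system
$$\pi(w_i-z_i)=t\,c(z_i)^2v_i\qquad(i\in\Z/n)$$
has a solution $\gamma^\circ\in T\times\mathbb D$ with $z_i=\sigma^iz^\circ$. These are $nd$ equations, and $T\times\mathbb D$ has dimension $nd+1$ at $\gamma^\circ$. Let $\Gamma$ be an irreducible component of the solution set through $\gamma^\circ$. Then $\dim\Gamma\geq1$.

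Let $\Gamma^*\subset\Gamma$ be the locus where no $c(z_i)$ vanishes. It contains $\gamma^\circ$, so it is dense and connected. By \eqref{star}, at each point of $\Gamma^*$ and for each $i$ we have
$$\text{either}\quad\delta_i\leq|t|\,|c(z_i)|\qquad\text{or}\quad\delta_i\geq|c(z_i)|.$$
These two conditions are closed and exclusive, and the first holds at $\gamma^\circ$. Hence
\begin{equation}
\label{bound}
\delta_i\leq|t|\,|c(z_i)|\leq\varepsilon\quad\text{on }\Gamma,\text{ for all }i.
\end{equation}
It follows that $\Gamma\to\mathbb D$ is proper. Its fibers are proper and lie in an affine space, so it is finite. It is therefore surjective. Take $\gamma\in\Gamma$ over $t=0$. By \eqref{bound}, at $\gamma$ we have $V(z_{i+1})=z_i$ for all $i$. So each $z_i(\gamma)$ is fixed by $V^n$.

\medskip
5. \emph{The orbit is not contained in $Z_0$.} On the cone, the tangent map of $V^n$ has the eigenvalues of \ref{transversal} together with $q^n$. Thus $(z_i)\mapsto(w_i-z_i)$ is injective on the Zariski tangent space of $T$ at $\gamma$. In other words, its coordinates generate the maximal ideal.

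Suppose that all the $c(z_i)$ vanish at $\gamma$. Then near $\gamma$ on $\Gamma$ we have, for some constant $C'$,
$$\max_i|c(z_i)|\leq C'\max_i\delta_i\leq C'|t|\max_i|c(z_i)|.$$
So the $c(z_i)$ vanish near $\gamma$, which contradicts the density of $\Gamma^*$. Hence some $z_i(\gamma)$ lies outside $\wt Z_0$. Its image in $Z_{b_i}$ is the required point.
\end{proof}

\section{Specialization of $F$-isocrystals to finite fields}

In this chapter $k$ is algebraically closed. Let $X$ be smooth, projective and connected of dimension $d\geq2$. Let $D\neq\emptyset$ be a strict normal crossing divisor and $X^\circ=X\setminus D$. Fix a large power of an ample line bundle. A \emph{good curve} is a smooth curve cut out by $d-1$ of its sections which meets $D$ transversally at smooth points.

The next lemma is a variant of the Lefschetz theorems of Abe--Esnault \cite[2.4]{AE} and D'Addezio \cite[4.4.3]{DA}. We need its first part without any convergence hypothesis.

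\begin{lemm}
\label{Lefschetz}
Let $C$ be a good curve.
\begin{enumerate}
\item Restriction of log isocrystals from $X$ to $C$ is fully faithful.
\item If a log isocrystal $E$ is semisimple and has a Frobenius structure, then $E|_C$ is semisimple.
\end{enumerate}
\end{lemm}

\begin{proof}
We first show that every subobject $N\subset E|_C$ extends to a subobject $N^*$ of $E$ over an open set $X^*$ whose complement has codimension $\geq2$. Fix $x_0\in C\setminus D$. Let $T$ be the space of tuples of sections defining good curves through $x_0$. Let $\mathcal C\to T$ be the universal curve and $\mathrm{ev}\colon\mathcal C\to X$ the evaluation. The isocrystal $\mathrm{ev}^*E$ is constant along the section $x_0$.

Lift this pointed family over an affine open subset of $T$ containing the point $C$. Over the generic fiber of the base, consider the subscheme of the relative Quot scheme parametrizing the degree $0$ subconnections of $\mathrm{ev}^*E$ with fiber $N_{x_0}$ along the section. Subconnections of degree $0$ are saturated, so this scheme is proper. A horizontal subbundle is determined by one fiber, so it is a closed subscheme of the base. The integrable connection extends $N$ to the formal neighborhood of its fiber. Hence this closed subscheme is the whole base. The resulting subbundle is stable under all logarithmic derivations, since this is true formally. By uniqueness these subbundles glue to a subobject $\wt N\subset\mathrm{ev}^*E$.

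Away from $x_0$, the scheme $\mathcal C$ is open in a vector bundle over $X$. By Bertini's theorem its image $X^*$ has complement of codimension $\geq2$. Pull $\wt N$ back by local sections of $\mathrm{ev}$. The results agree, because a subobject of a constant isocrystal on a connected fiber of $\mathrm{ev}$ is constant. They glue to the required $N^*$.

For 1, apply this to the graph of a morphism. The projection from $N^*$ to the source has as determinant a nonzero horizontal map of line bundles without poles, so it is an isomorphism. The resulting morphism on $X^*$ extends to $X$ by Hartogs' theorem.

For 2, let $N$ be the socle of $E|_C$. It is stable under Frobenius, so $\det N^*$ is a rank one $F$-isocrystal on $X^*$ without poles. Up to a twist it is given by a character of $\pi_1(X^*)=\pi_1(X)$ \cite{Cr}, so it extends to $X$. Its map to $\bigwedge^{\mathrm{rk}N}E$ extends by Hartogs' theorem. The kernel of the wedge product with this map extends $N^*$ to $X$. A complement of it in $E$ restricts to a subobject of $E|_C$ meeting the socle trivially. This complement is therefore zero.
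\end{proof}

\begin{empt}
\label{stable}
Let $E$ be an absolutely simple log isocrystal of rank $r$ with a Frobenius structure. By \ref{Lefschetz}, it is absolutely simple on every good curve. We modify it so as to obtain a point of a fine moduli space.

Blow up a smooth point of $D$, and replace $(X,D)$ by the result. This does not change $X^\circ$. Let $\Xi$ be the exceptional divisor, and choose an ample $H$ with $H^{d-1}\cdot\Xi=1$. On the fiber of $E$ at the center, choose a nonzero linear form which kills the image of the residue. It defines $E^\flat=\ker(E\to\OO_\Xi)$. This has degree $-1$, and its residue along $\Xi$ has characteristic polynomial $t^{r-1}(t-1)$. One recovers $E$ as
\begin{equation}
\label{recover}
E=\ker\bigl(E^\flat(\Xi)\xrightarrow{\ \mathrm{residue}\ }E^\flat(\Xi)|_\Xi\bigr).
\end{equation}

The sections of $E^\flat$ lying in a $\nabla$-stable lattice at the Gauss point form a coherent log crystal with torsion free reduction. Apply Langton's algorithm \cite[2.B.1]{HL} to it, as is done for crystals in \cite{ES}. If the algorithm did not stop, it would produce a $\V$-flat quotient crystal of rank strictly between $0$ and $r$. This contradicts simplicity on a good curve. So $E^\flat$ has a lattice with torsion free slope semistable reduction. The reduction is stable, because its degree is $-1$.

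Spread $(X,D,H)$ out over a base $B$ as in \ref{setup}. Consider the stable torsion free integrable log connections with the same Hilbert polynomial as this reduction. As rank and degree are coprime, they have a fine moduli scheme $\mathcal M$ over $B$ \cite[1.1]{La}. The characteristic polynomial of the $p$-curvature has coefficients in the spaces $H^0(X,F^*\mathrm{Sym}^i\Omega^1(\log D))$, $i\leq r$. Let $h_X$ denote their coordinates. The reduced locus $\mathcal N=\{h_X=0\}$ is projective over $B$ \cite[5.2]{La2}.
\end{empt}

\begin{empt}
Let $A$ be an $\OO(\fB)$-algebra in which $p$ is nilpotent. A \emph{family of crystals} over $A$ consists of $A$-flat finitely presented modules with quasi-nilpotent integrable log connections on the base changes to $A$ of local liftings of $(X,D)$, glued along Taylor isomorphisms. No global lifting of $X$ is needed. Moduli of crystals are also studied in \cite{OS}.
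\end{empt}

\begin{lemm}
\label{formal}
Consider the families of crystals whose reduction modulo $p$ lies in $\mathcal M$, up to local isomorphism on the base. They are represented by a noetherian formal scheme $\fP$ over $\fB$, and $\fP/p$ is the completion of $\mathcal M$ along $\mathcal N$.
\end{lemm}

\begin{proof}
We follow Schlessinger's construction over an affine open subset $\Spec A_0\subset\mathcal N$, with universal family $\E_0$. For an $A_0$-module $I$, put $T^i(I)=\Ext^i(\E_0,\E_0\otimes I)$, computed among integrable log connections. For a square-zero extension with kernel $I$, the obstruction to lifting a family lies in $T^2(I)$, and the liftings form a torsor under $T^1(I)$ \cite{Lo}. Automorphisms are scalars, so they always lift. The $T^i$ are coherent functors, by the de Rham resolution and the properness of $X$.

Suppose we have a family over a nilpotent thickening $A_m$ of $A_0$ such that the Kodaira--Spencer map $\mathrm{Der}_{\fB}(A_m,I)\to T^1(I)$ is injective for all $I$. Let $\mathrm{Ex}(I)$ be the group of square-zero extensions by $I$ of $A_m$ together with its family. The exact sequence
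$$\mathrm{Der}_{\fB}(A_m,I)\to T^1(I)\to\mathrm{Ex}(I)\to\mathrm{Exal}_{\fB}(A_m,I)\to T^2(I)$$
shows that $\mathrm{Ex}$ is coherent. The injectivity assumption shows that it is left exact. It is therefore corepresented by a finite module \cite{Ha}. Let $A_{m+1}$ be the universal extension.

Take a derivation of $A_{m+1}$ with zero Kodaira--Spencer class. Its restriction to $\ker(A_{m+1}\to A_m)$ pushes the universal extension out to the trivial one, so this restriction vanishes. The derivation thus factors through $A_m$, and is zero. Hence the induction continues, and each $\Spec A_m$ is a subfunctor of our functor.

Now take a family over a noetherian ring $A$ with nilradical $\mathfrak n$. Suppose its restriction to $A/\mathfrak n^{m+1}$ comes from $A_m$. Patching gives a family over $A_m\times_{A/\mathfrak n^{m+1}}A/\mathfrak n^{m+2}$. So its restriction to $A/\mathfrak n^{m+2}$ comes from $A_{m+1}$. Thus $\varinjlim\Spec A_m$ represents the functor over our open subset, and $\Spec A_m$ is the $m$-th infinitesimal neighborhood of $\Spec A_0$ in it. Modulo $p$ it is the completion of $\mathcal M$. Hence $\varprojlim A_m$ is noetherian. These formal schemes glue.
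\end{proof}

\begin{empt}
\label{invariants}
Let $C_0\subset X$ be a smooth connected curve meeting $D$ transversally at smooth points, and put $C_0^\circ=C_0\setminus D$. For an overconvergent $F$-isocrystal $E$ on $X^\circ$ put
$$H^1_{\mathrm p}(E)=\mathrm{Im}\bigl(H^1_c(C_0^\circ,E)\to H^1(C_0^\circ,E)\bigr),\qquad
I(E)=H^1_{\mathrm p}(E)\cap\mathrm{Im}\,H^1(X^\circ,E).$$
Poincar\'e duality on $H^1_{\mathrm p}$ induces a pairing
\begin{equation}
\label{pairing}
I(E)\times I(E^\vee)\to K.
\end{equation}
These definitions extend to log isocrystals. We use log crystalline cohomology, and for $H^1_c$ the de Rham complex of $E(-D)$ on a lifting of $C_0$. By (A) the two definitions agree when both apply.
\end{empt}

\begin{theo}
\label{specialization}
Suppose that $(X,D,C_0)$ is the fiber at $\xi$ of a family over $B$. Let $E$ be an absolutely simple overconvergent isocrystal on $X^\circ$, with a Frobenius structure and unipotent monodromy along $D$.

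Then there exist a point $b$ of $B$ with values in a finite field, and an isocrystal $E_b$ on $X_b^\circ$ with the same properties and with coefficients in a finite extension of $\Q_p$, such that $\dim I(E)$, $\dim I(E^\vee)$ and the rank of \eqref{pairing} are the same for $E_b$ as for $E$.
\end{theo}

\begin{proof}
We may replace $B$ by any base dominating it. We apply \ref{stable}, with a center outside $C_0$.

1. \emph{Choice of curves.} There are good curves $C_1,\dots,C_l$ with the following property. For every $y\in\mathcal N$, consider the $C_j$ at whose generic point the sheaf $y$ is locally free. Then restriction to these curves is injective on $H^0(X,F^*\mathrm{Sym}^i\Omega^1(\log D))$ for $i\leq r$.

For a single $y\in\mathcal N(k)$ this is possible, since good curves pass through a general point in a general direction. The condition is open in $y$. We conclude by quasi-compactness and by changing $B$.

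Lift the pointed curves $C_j$ over $\fB$ and apply \ref{product} to them. Replace $\sigma$ by a power as in \ref{summary}.

\medskip
2. \emph{A proper family.} Replace $\fP$ by the closed formal subscheme where the residues have the same characteristic polynomials as those of $E^\flat$. Let $P$ be its generic fiber. It has no boundary over $S$, because $\mathcal N$ is proper over $B$.

For $y\in P$, the Fitting ideals of the corresponding $E_y^\flat$ are stable under logarithmic derivations. So the locus where $E_y^\flat$ is not locally free is a union of strata of $D$. It has codimension $\geq2$, since the reduction is torsion free. Hence it misses the $C_j$, and it is empty for $y$ in a Zariski open subset of $P$.

Formula \eqref{recover} defines a coherent crystal $\E$ over $\fP$. On the generic fiber it is locally free wherever the $E_y^\flat$ are, and there its fibers $E_y$ have nilpotent residues. Restriction to the curves gives
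$$\alpha\colon P\to M^\an,\qquad y\mapsto([E_y|_{C_j}])_{1\leq j\leq l}.$$
By \ref{lattice} and step 1, we have $|h_X|^{p^a}\leq|p|^{1/p}$ on $\alpha^{-1}(U)$. Since $(p,h_X)$ is an ideal of definition of $\fP$, the domain $\alpha^{-1}(U)$ is compact. Thus $\alpha^{-1}(U)\to U$ is proper.

The lattice of \ref{stable} gives $y_0\in P_{[\xi]}(K)$ with $E_{y_0}=E$. Put $x=\alpha(y_0)$. The Frobenius structure and \ref{lattice} show that $x\in U$ and $V(\sigma x)=x$. Let $P_1$ be the Zariski closure of $y_0$ in $\alpha^{-1}(U)$. By the proper mapping theorem, $Z=\alpha(P_1)$ is the Zariski closure of $x$.

\medskip
3. \emph{Generic properties.} The log crystalline cohomology complexes of $\E$ and of its dual commute with derived base change on $\fP$. Modulo an ideal of definition they are de Rham cohomology on a proper scheme, so their cohomology is coherent. The same holds on $C_0$.

The space $P_1$ is reduced and irreducible. Hence these cohomology sheaves, and the kernels and cokernels of the maps in \ref{invariants}, are locally free on a dense Zariski open subset. Every such subset contains $y_0$. So there is a dense Zariski open $P^\circ\subset P_1$ over which $E_y$ is a log isocrystal, $E_y|_{C_1}$ is absolutely simple, and the three invariants are those of $E$.

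The fibers of $P_1\to Z$ have dimension at least $\dim P_1-\dim Z$. Let $Z_0\subset Z$ be the locus over which the fiber of $P_1\setminus P^\circ$ has at least this dimension. It is closed and different from $Z$, and $Z\setminus Z_0\subset\alpha(P^\circ)$.

\medskip
4. By \ref{closing}, there are $b\in B(\F_{q^n})$ and a rigid point $y\in P^\circ_{[b]}$ such that $\alpha(y)$ is fixed by $V^n$. The simple connection $E_y|_{C_1}$ is then isomorphic to its pull-back by the $q^n$-th power Frobenius. By the first part of \ref{Lefschetz}, applied after extending the finite field to $\overline\F_p$, this isomorphism extends to $X_b$. So $E_y$ has a Frobenius structure, and (A) gives $E_b$.
\end{proof}

\section{The decomposition theorem and the Hard Lefschetz Theorem}

The field $k$ is again an arbitrary perfect field.

\begin{empt}
Let $f\colon X^\circ\to T$ be a smooth affine morphism of relative dimension $1$, with $T$ smooth and connected. For an overconvergent $F$-isocrystal $E$ on $X^\circ$ put
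$$H(E)=\mathrm{Im}(R^1f_!E\to R^1f_+E),$$
with the classical numbering of degrees. It is an isocrystal on a dense open subset of $T$.

We say that an isocrystal $H$ on $T$ has \emph{property} (P) if the pairing between $H^0(T,H)$ and $H^0(T,H^\vee)$ is nondegenerate. Semisimple isocrystals have (P). The property is insensitive to shrinking $T$ and to finite radicial covers. It passes to direct summands and to finite \'etale push-forwards. Hence it can be checked after a generically finite dominant base change.

We call $f$ \emph{elementary} if it has a section and if $X^\circ$ is the complement of disjoint sections in a smooth projective family of geometrically connected curves.
\end{empt}

\begin{lemm}
\label{translation}
Suppose that $f$ is elementary, and that $E$ is semisimple with unipotent monodromy along the removed sections. Let $C_0^\circ$ be the fiber over $t\in T(k)$. Then $H(E)$ is an isocrystal on $T$, and it has (P) if and only if \eqref{pairing} is nondegenerate.
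\end{lemm}

\begin{proof}
By \cite{Lz}, the $R^if_!E$ are overconvergent isocrystals as soon as the Swan conductor on the fibers is constant. Here it is zero. By duality the $R^if_+E$ are isocrystals too.

The functor $f_!$ commutes with $t^+$, and $f_+$ commutes with $t^!$. The purity morphisms $\theta$ of \cite[1.6]{Ca} are compatible with the base change maps, and they are isomorphisms on isocrystals. So the formation of $f_+E$ also commutes with $t^+$. Thus $H(E)_t=H^1_{\mathrm p}(E)$, and Poincar\'e duality identifies $H(E^\vee)$ with $H(E)^\vee$.

It remains to see that $H^0(T,H(E))=I(E)$. The subobject $f^*R^0f_+E$ of $E$ is a direct summand, and $f$ has a section. So $H^2(T,R^0f_+E)\to H^2(X^\circ,E)$ is injective. By the Leray spectral sequence, $H^1(X^\circ,E)\to H^0(T,R^1f_+E)$ is surjective. Finally, a horizontal section lies in $H(E)$ if and only if its value at $t$ does.
\end{proof}

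\begin{prop}
\label{propertyP}
If $E$ is semisimple, then $H(E)$ has (P) on a dense open subset of $T$.
\end{prop}

\begin{proof}
We may shrink $X^\circ$, since generically $H(E)$ is a direct image of the intermediate extension of $E$. We may pass to generically finite covers of $T$ and of $X^\circ$. Indeed, after shrinking they are composed of finite \'etale and finite radicial maps. They preserve semisimplicity, and the old $H(E)$ pulls back to a summand of the new one.

By (A), we may thus assume that $E$ has unipotent monodromy along every boundary divisor, and that $f$ is elementary with stable pointed fibers. After a further alteration of $T$, this family extends to a stable one over a projective normal crossing compactification of $T$ \cite[2.24, 4.1]{dJ}. Its total space is log regular. A logarithmic resolution \cite{Ni} gives a pair $(X,D)$ as in Chapter 3, and does not change the family over $T$. Let $C_0$ be the fiber over a closed point of $T$, which we may assume rational. The case $\dim T=0$ is trivial, so $\dim X\geq2$.

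By \ref{translation}, we must show that \eqref{pairing} is nondegenerate. This question commutes with extension of scalars. Semisimplicity is preserved when we pass to $\overline k$, since the socle is Galois stable and descends. So we may assume that $k$ is algebraically closed and that $E$ is simple.

Finite extensions of $K$ now have trivial Brauer group, so $\End(E)$ is a commutative field. The Frobenius structure extends $\sigma$ to it. Replacing $K$ by $\End(E)$, we may assume that $E$ is absolutely simple.

Spread out the whole geometric situation and apply \ref{specialization}. By (B), $E_b$ is pure. So $H(E_b)$ is pure, hence semisimple. By \ref{translation} the pairing is nondegenerate for $E_b$, and therefore for $E$.
\end{proof}

\begin{prop}
\label{generic}
Let $T$ be smooth and connected, let $f\colon\PP^1_T\to T$ be the projection, and let $\E\in\Hol(\PP^1_T/K)$ be semisimple. Then $\HH^0f_+\E$ is semisimple on a dense open subset of $T$.
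\end{prop}

\begin{proof}
We may assume that $\E$ is simple. If its support is a proper subvariety, then generically on $T$ it is empty or finite. The claim is clear for finite \'etale and finite radicial maps.

Otherwise, after shrinking $T$, we have $\E=j_{!+}E$. Here $E$ is a simple isocrystal on the complement of a divisor finite over $T$. The kernel of $j_!E\to\E$ and the cokernel of $\E\to j_+E$ are supported on this divisor. Hence $\HH^0f_+\E=H(E)$.

Let $N\subset H(E)$ be a simple subisocrystal. Then $f^*N$ is simple by \cite[1.19]{Ca}. In a Tannakian category of characteristic zero, tensor products of semisimple objects are semisimple. So \ref{propertyP} applies to $E\otimes f^*N^\vee$, and $H(E)\otimes N^\vee$ has (P). This says that the trace pairing between $\Hom(N,H(E))$ and $\Hom(H(E),N)$ is nondegenerate. Hence $N$ is a direct summand. As this holds for every $N$, the isocrystal $H(E)$ is semisimple.
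\end{proof}

\begin{empt}
\label{Fourier}
Semisimplicity is insensitive to a finite extension of coefficients in the sense of \cite[1.4]{Ab}. We may therefore use the Artin--Schreier isocrystals $\mathcal L(g)$. For $m\geq2$ prime to $p$, and for a complex $N$ on $\A^1\times T$, put
$$\Psi_m(N)=\mathrm{pr}_{2!}\bigl(\mathrm{pr}_1^+N\otimes\mathcal L(x^m+xy)\bigr)[1].$$
By Fourier inversion, $\Psi_m$ is an equivalence, whose inverse has kernel $\mathcal L(-x^m-xy)$. Both functors are left t-exact, because the projections are smooth and affine \cite[1.3.13]{AC}. So both are t-exact. They commute with pull-backs and with proper push-forwards in $T$.
\end{empt}

\begin{lemm}
\label{support}
Let $N$ be a simple module on $\A^1\times T$, and let $T_N$ be the closure of the image of its support in $T$. For all but at most one $m$, the support of $\Psi_m(N)$ is $\A^1\times T_N$.
\end{lemm}

\begin{proof}
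Since $\Psi_m$ is an equivalence over every open subset of $T$, the support of $\Psi_m(N)$ is an irreducible subset of $\A^1\times T_N$ which dominates $T_N$. Suppose that it is generically finite over $T_N$ for two values $m\neq m'$. Restrict to a general closed point $t\in T_N$, and extend $k$ if necessary. Then $N_t\neq0$, while $\Psi_m(N_t)$ and $\Psi_{m'}(N_t)$ have finite support.

By inversion, a constituent of $N_t$ has both the form $\mathcal L(-x^m+ax)$ and the form $\mathcal L(-x^{m'}+a'x)$. These have different Swan conductors at infinity, a contradiction.
\end{proof}

\begin{theo}[Decomposition theorem]
\label{decomposition}
Call a complex semisimple if it is a direct sum of shifts of simple objects of $\Hol$. If $f\colon X\to Y$ is a proper morphism of realizable $k$-varieties, then $f_+$ preserves semisimple complexes.
\end{theo}

\begin{proof}
The statement is stable under composition and holds for closed immersions. It suffices to treat a simple module $\E$.

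1. Let $f$ be the projection $\PP^1_Y\to Y$. If $\E=f^+N[1]$, then $N$ is simple and $f_+\E\cong N[1]\oplus N[-1]$ by \cite[1.15]{Ca}. Otherwise $\E$ has no nonzero constant subobject or quotient, so $f_+\E$ is a module by \cite[1.20]{Ca}.

Semisimplicity of a module is local on $Y$. Indeed, the decomposition by strict supports is canonical and glues, and each summand is an intermediate extension. We may thus assume that $Y$ is affine, and then that $Y=\A^n$.

Apply functors $\Psi_{m_1},\dots,\Psi_{m_n}$ in the successive coordinates of $\A^n$, and let $\Psi$ be their composite. By \ref{support}, we can choose the $m_i$ one after the other so that every constituent of $\Psi f_+\E$ has support $\A^n$. This module is then the intermediate extension of its restriction to any dense open subset. But $\Psi f_+\E=f_+\Psi\E$, and $\Psi\E$ is semisimple. By \ref{generic}, $\Psi f_+\E$ is semisimple. Hence so is $f_+\E$.

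2. Let $f$ be the projection $\PP^d_Y\to Y$. Let $g\colon(\PP^1)^d_Y\to\PP^d_Y$ be the quotient by the symmetric group, which is finite and flat. By step 1 the theorem holds for $fg$. It also holds for $g$, which factors through its graph.

The trace map \cite[1.5]{Ab} makes $\E$ a summand of $g_+\HH^0g^+\E$. So $\E$ is a constituent, and hence a summand, of $g_+\E'$ for some simple $\E'$. Then $f_+\E$ is a summand of the semisimple complex $(fg)_+\E'$. This proves the theorem for projective morphisms.

3. In general, we may assume that $X$ is the support of $\E$. Chow's lemma gives a birational $g\colon X'\to X$ with $g$ and $fg$ projective. Let $\E'$ be the simple module on $X'$ which agrees generically with $\E$. By step 2, $\E$ is a summand of $g_+\E'$, and we conclude as before.
\end{proof}

\begin{theo}[Hard Lefschetz Theorem]
\label{HL}
Let $f\colon X\to Y$ be a projective morphism of realizable varieties over the perfect field $k$. Let $\E\in\Hol(X/K)$ be semisimple, and let $\eta$ be a Chern class of a relative hyperplane in the sense of \cite[2.6]{Ca}. Then, for every $r\geq0$,
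$$\eta^r\colon\HH^{-r}f_+\E\to\HH^rf_+\E(r)$$
is an isomorphism.
\end{theo}

\begin{proof}
We follow the proof of \cite[2.7]{Ca}, and omit Tate twists. We may assume that $X=\PP^d_Y$ and $r\geq1$. Put $\check Y=\check\PP^d\times Y$. Let $g\colon\PP^d_{\check Y}\to\check Y$ be the projection, $i$ the inclusion of the universal hyperplane, and $\pi=gi$. Let $\G$ be the pull-back of $\E$ to $\PP^d_{\check Y}$, shifted by $d$, and put $\wt\G=i^+\G[-1]$. The universal hyperplane is a projective bundle over $X$, so $\wt\G$ is a semisimple module by \cite[1.19]{Ca}.

The $\HH^jg_+\G$ are the shifted pull-backs of the $\HH^jf_+\E$. The class of $i$ and the class $\eta$ act on them in the same way, as one sees over a rational point of $\check\PP^d$. So the pull-back of our map is the composite
$$\HH^{-r}g_+\G\longrightarrow\HH^{1-r}\pi_+\wt\G\xrightarrow{\ \eta^{r-1}\ }\HH^{r-1}\pi_+\wt\G\longrightarrow\HH^rg_+\G,$$
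where the outer arrows are the restriction and Gysin maps.

Suppose $r=1$. The outer arrows are then the inclusion of the largest subobject of $\HH^0\pi_+\wt\G$ coming from $Y$, and the projection onto the largest quotient coming from $Y$. This is shown in steps 1.b) and 1.c) of the proof of \cite[2.7]{Ca}, which do not use purity. By \ref{decomposition}, $\HH^0\pi_+\wt\G$ is semisimple. So the composite is an isomorphism.

Suppose $r\geq2$. The complement of the universal hyperplane is affine over $\check Y$, so the outer arrows are isomorphisms \cite[2.3]{Ca}. The middle arrow is an isomorphism by induction on $r$, applied to $\pi$ and $\wt\G$.
\end{proof}

\begin{rem}
\label{final}
1. Pure modules over a finite field are semisimple by (B), so \ref{HL} contains \cite[2.7]{Ca}. It also applies to the semisimple objects of $F\text{-}\Hol(X/K)$, since the socle is stable under Frobenius. In particular it applies to $p$-adic intersection cohomology over any perfect field.

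2. Let $X$ be smooth and projective over an algebraically closed field. The theorem applies to the unit-root $F$-isocrystal of any semisimple $p$-adic representation of $\pi_1(X)$, whether or not this representation is arithmetic.

3. Let $E$ be a nonsplit extension of $\OO$ by $\OO$ on a smooth projective curve of positive genus. It defines an object of $\Hol$. Here $H^0(E)$ is the $H^0$ of the subobject and $H^2(E)$ is the $H^2$ of the quotient. So $\eta\colon H^0(E)\to H^2(E)$ is zero, and the semisimplicity hypothesis cannot be removed.
\end{rem}

\end{document}
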